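\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection\alph{subsection}}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{dfn}[equation]{Definition}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Char}{\operatorname{char}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\tX}{\widetilde{\mathcal X}}

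\title[Norm varieties in arbitrary characteristic]
{Norm varieties and rationality of cycles in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Norm varieties, Chow groups and motives, Kato--Milne cohomology, Milnor operations}

\begin{document}

\begin{abstract}
Let $p$ be a prime and $s$ a symbol in $H^{n+1}(F,\Z/p(n))$.
For $F$ of characteristic $0$, Karpenko and Merkurjev proved that passing to the
function field of an $A$-trivial $p$-generic splitting variety of $s$ creates no
new $p$-local cycle classes of codimension $<(p^n-1)/(p-1)$ on any variety.
We prove this over every field, characteristic $p$ included, and show that the
bound is always sharp. Without $A$-triviality, we determine which classes in
this range come from $F$. For every nonzero symbol we give an explicit splitting
variety for which surjectivity holds with integer coefficients.
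The proof rests on a construction of smooth projective norm varieties that
needs no resolution of singularities, and on a computation of the Chow groups
of Rost motives in all characteristics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and an integer $n\geq1$, and put
\[
d=p^n-1,\qquad b=(p^n-1)/(p-1).
\]
For a field $F$, let $H^{n+1}(F)$ be the \'etale motivic cohomology group
$H^{n+1}(F,\Z/p(n))$. It is $H^{n+1}(F,\mu_p^{\otimes n})$ if $\Char F\ne p$,
and the Kato--Milne cohomology group if $\Char F=p$. A \emph{symbol} is a class
\[
s=\chi\cup(a_1)\cup\dots\cup(a_n),\qquad \chi\in H^1(F,\Z/p),\quad a_k\in F^\times .
\]
Call a variety \emph{isotropic} if it has a closed point of degree prime to $p$.
A smooth geometrically integral $F$-variety $V$, complete or not, is a
\emph{$p$-generic splitting variety} of $s$ if the extensions $L/F$ with $s_L=0$
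are exactly those for which $V_L$ is isotropic. If $V$ is also projective of
dimension $d$, it is a \emph{norm variety}. Let $\CH$ denote Chow groups with
coefficients in $\Z_{(p)}$. A smooth complete variety $V$ is \emph{$A$-trivial}
if $\deg:\CH_0(V_L)\to\Z_{(p)}$ is bijective whenever $V(L)\ne\emptyset$.

Following work of Vishik \cite{Vi} and Zainoulline \cite{Za}, Karpenko and
Merkurjev proved in \cite[Theorem 1.1]{KM} that, if $\Char F=0$ and $V$ is an
$A$-trivial $p$-generic splitting variety, then
$\CH^i(Y)\to\CH^i(Y_{F(V)})$ is surjective for all $i<b$ and all equidimensional $Y$.
In positive characteristic the statement is known for Pfister quadrics in
characteristic $\ne2$ \cite[Example 4.6]{KM}, and there are results of Fino
for $n=2$ \cite{Fi1,Fi2}. A weaker statement, for smooth $Y$ and up to elements
of exponent $p$, is proved in characteristic $\ne p$ in \cite[Theorem SC.1]{KM},
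assuming that a variety with a special correspondence is given.

We remove the hypothesis on the characteristic, and we allow every $p$-generic
splitting variety (see Theorem \ref{main} for a statement covering all
codimensions, and Proposition \ref{sharp} for sharpness):

\begin{thm}\label{intro1}
Let $F$ be an arbitrary field, $V$ a $p$-generic splitting variety of a symbol
$s\in H^{n+1}(F)$, and $Y$ an equidimensional $F$-variety. For $i<b$, a class in
$\CH^i(Y_{F(V)})$ comes from $\CH^i(Y)$ if and only if its two images in
$\CH^i(Y_{F(V\times V)})$ coincide. In particular, if $V$ is complete and
$A$-trivial, then
\[
\CH^i(Y)\to\CH^i(Y_{F(V)})
\]
is surjective for $i<b$. If $s\ne0$, the bound $b$ is sharp for every $F$ and $V$.
\end{thm}

In Section \ref{explicit} we show that every nonzero symbol has a $p$-generic
splitting variety for which the condition on the two images always holds.
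This gives the following result (see Theorem \ref{mainZ}):

\begin{thm}\label{intro2}
Let $s\ne0$ be a symbol over an arbitrary field $F$. If $\Char F\ne p$, let $W$ be
its (open) standard norm variety. If $\Char F=p$ and $\chi$ is the Artin--Schreier
class of $a_0\in F$, let $W$ be the affine hypersurface
\[
\sum_{I\in\{0,\dots,p-1\}^n}a_1^{I_1}\cdots a_n^{I_n}\,w_I^p\;-\;w_0\;=\;a_0 .
\]
Then $\dim W=d$, a dense open subset of $W$ is a $p$-generic splitting variety of
$s$, and the homomorphism of Chow groups with integer coefficients
$\CH^i(Y;\Z)\to\CH^i(Y_{F(W)};\Z)$ is surjective for all $i<b$ and all
equidimensional $Y$.
\end{thm}

We do not know whether $W$ always has a smooth compactification, which is why
we admit non-complete varieties. In characteristic $0$, Theorems \ref{intro1}
and \ref{intro2} follow from \cite{KM} with little extra work. Their substance lies
in positive characteristic, where the objects used in \cite{KM} must first be
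constructed (see Theorems \ref{exist} and \ref{chow}):

\begin{thm}\label{intro3}
Every nonzero symbol over every field has a norm variety carrying a Rost motive.
The Chow groups of this motive are given by the same table as in characteristic $0$.
\end{thm}

The norm varieties of \cite{SJ} are compactified by resolution of singularities.
In Section \ref{norm} we start instead from a variant of a hypersurface written
down by Rost \cite[\S3]{Ro}. It has a smooth projective model, obtained by blowing
up strata of a normal crossings divisor, and this construction works over a discrete
valuation ring. The Rost motive can then be specialized from characteristic $0$.
Specialization does not determine its Chow groups, because cycles need not lift.
We compute them in Appendix \ref{CG} by the method of \cite{OVV} and \cite{MS}.
This requires the Milnor operations, which in characteristic $p$ come from the work
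of Annala and Elmanto \cite{AE}; they are discussed in Appendix \ref{MO}.

\medskip
Our conventions are as follows. A variety is a separated scheme of finite type
over a field. Cycles, Chow groups and motives have coefficients in
$\Lambda=\Z_{(p)}$ unless we say otherwise. We write $M\{j\}$ for $M(j)[2j]$.
For a Chow motive $\cR=(X,\rho)$ and a variety $Y$, the group $\CH(\cR\times Y)$ is
the direct summand $\CH(X\times Y)\circ\rho$ of $\CH(X\times Y)$.
We write $\sigma_e(\mathcal E)$ for the sum of the $e$th powers of the Chern roots of
a virtual bundle $\mathcal E$, and $\sigma_e(X)=\deg\sigma_e(T_X)$ for $X$ smooth
projective of dimension $e$. A field is \emph{$p$-special} if the degrees of its
finite extensions are powers of $p$. Finally,
$s^{(k)}=\chi\cup(a_1)\cup\dots\cup(a_k)$ for $0\leq k\leq n$.

\section{Constant classes}\label{constant}

Fix an equidimensional $F$-variety $Y$ and an integer $i$, and put
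$N(L)=\CH^i(Y_L)$. Classes coming from $N(F)$ are called \emph{rational}.

Let $V$ be a smooth geometrically integral $F$-variety and $\alpha\in N(F(V))$.
Choose $\tilde\alpha\in\CH^i(V\times Y)$ restricting to $\alpha$. For a closed point
$x$ of $V_L$, pull $\tilde\alpha_L$ back along the regular embedding
$x\times Y\to V_L\times Y$ and push the result forward to $Y_L$. By linearity we get
the \emph{value} $\alpha(z)\in N(L)$ at any $0$-cycle $z$ on $V_L$.
It does not depend on $\tilde\alpha$. Indeed, the pull-back is the composite of the
specialization homomorphisms \cite[\S20.3]{Fu} attached to a regular system of
parameters at $x$, so it factors through $N(L(V))$.

Values are compatible with extension of $L$ and with pull-back of $\tilde\alpha$ along
morphisms of smooth varieties. The value at the generic point is $\alpha$.
If $V$ is complete, $\alpha(z)=\tilde\alpha_*(z)$ depends only on the class of $z$
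in $\CH_0(V_L)$.

\begin{dfn}
A class $\alpha\in N(F(V))$ is \emph{constant} if its two images in
$N(F(V\times V))$ coincide. We write $C(V)$ for the group of constant classes
modulo rational classes.
\end{dfn}

\begin{example}\label{Atriv}
If $V$ is complete and $A$-trivial, every class is constant, because the two
generic points have the same class in $\CH_0(V_{F(V\times V)})$.
\end{example}

\begin{lemma}\label{values}
\begin{enumerate}
\item If $\alpha$ is constant, $v\in V(L)$, and $z$ is a $0$-cycle on $V_L$, then
$\alpha(z)=\deg(z)\,\alpha(v)$.
\item If $V$ has a $0$-cycle of degree $m$, then $m$ kills both $C(V)$ and the kernel
of $N(F)\to N(F(V))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Evaluating the equality of the two images at a point $(v,v')$ of $V\times V$ gives
$\alpha(v)=\alpha(v')$. Apply this over the residue field of each point of $z$ and
take norms to get (1). For (2), let $z$ be a $0$-cycle of degree $m$ on $V$.
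By (1) with $v$ the generic point, $m\alpha=\alpha(z)_{F(V)}$ for constant $\alpha$.
For $y\in N(F)$, the value of $y_{F(V)}$ at $z$ is $my$.
\end{proof}

\begin{lemma}\label{equiv}
If $V$ and $V'$ are $p$-generic splitting varieties of the same symbol, then
$C(V)\simeq C(V')$.
\end{lemma}

\begin{proof}
Each variety has a $0$-cycle of degree $1$ over the function field of the other.
By Lemma \ref{values}(2), both $N(F(V))$ and $N(F(V'))$ embed into $N(F(V\times V'))$.
We show that the two groups of constant classes have the same image there.
Let $\alpha\in N(F(V))$ be constant, and put $\alpha'=\alpha(z)$ for a $0$-cycle $z$
of degree $1$ on $V_{F(V')}$. By Lemma \ref{values}(1), $\alpha'$ and $\alpha$ agree
over $F(V\times V')$. So the two images of $\alpha'$ in $N(F(V'\times V'))$ agree over
$F(V\times V'\times V')$, and they are equal by Lemma \ref{values}(2).
Thus $\alpha'$ is constant, and we conclude by symmetry.
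\end{proof}

\section{Norm varieties and Rost motives}\label{norm}

\subsection{A smooth projective model}

Let $O$ be a field or a discrete valuation ring. A \emph{good triple} $(V,D,f)$
consists of a smooth projective $O$-scheme $V$, a relative simple normal crossings
divisor $D$, and an invertible function $f$ on $V\setminus D$ such that
$\dlog f$ is a nowhere vanishing section of the vector bundle $\Omega^1_{V/O}(\log D)$.

\begin{lemma}\label{triple}
Let $(V,D,f)$ be a good triple.
\begin{enumerate}
\item After a sequence of blow-ups with centers in $D$, we get a good triple for which
$f$ extends to a morphism $V\to\PP^1_O$.
\item If $f$ so extends and $c\in O^\times$, then $V_c=f^{-1}(c)$ is smooth over $O$, and
$D+V_c$ is a relative simple normal crossings divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\operatorname{div}f=\sum m_jD_j$, where the components $D_j$ of $D$ are smooth
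but may be disconnected. Call $(j,k)$ \emph{bad} if $m_j>0>m_k$ and
$D_j\cap D_k\ne\emptyset$. Take a bad pair with $m_j-m_k$ maximal, blow up $D_j\cap D_k$,
and replace $D$ by its reduced total transform. The new logarithmic cotangent bundle
is the pull-back of the old one, so the triple stays good. The strict transforms of
$D_j$ and $D_k$ are disjoint. The exceptional divisor has multiplicity $m_j+m_k$,
strictly between $m_k$ and $m_j$, and it meets only components that met both
$D_j$ and $D_k$. Hence every new bad pair has smaller difference, and the process
terminates. When no bad pair is left, $f$ or $f^{-1}$ is regular near each point.

(2) Near $x\in V_c$ choose relative \'etale coordinates $z_j$ such that
$D=\{z_1\cdots z_r=0\}$ and $z_1(x)=\dots=z_r(x)=0$. The function $f$ is a unit at $x$, and
\[
f\dlog f=\sum_{j\leq r}z_j\frac{\partial f}{\partial z_j}\dlog z_j
+\sum_{j>r}\frac{\partial f}{\partial z_j}\,dz_j .
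\]
The first sum vanishes at $x$. So $\partial f/\partial z_j$ is nonzero at $x$ for some $j>r$.
\end{proof}

Let $A$ be a cyclic \'etale $O$-algebra of degree $p$, and let $a_1,\dots,a_n\in O^\times$.
Define polynomials $f_k$ in $p^k$ variables by $f_1=N_{A/O}$ and
\[
f_{k+1}(t_0,\dots,t_{p-1})=f_k(t_0)\prod_{j=1}^{p-1}\bigl(1-a_kf_k(t_j)\bigr),
\]
where each $t_j$ is a block of $p^k$ variables. This is Rost's recursion
\cite[\S3]{Ro}, started from the norm form in place of $t^p$.
We have $f_n=N_{A/O}\cdot g$, with $g$ a polynomial in the remaining variables.
So the hypersurface $a_nf_n=1$ is a torsor under the norm one torus of $A$ over the open
set $g\ne0$. In particular, its fibers over $O$ are geometrically integral.

\begin{prop}\label{model}
There is a smooth projective $O$-scheme $\mathfrak X$ whose fibers are geometrically
integral of dimension $d$ and birational to the fibers of the hypersurface $a_nf_n=1$.
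\end{prop}

\begin{proof}
We construct good triples $(V_k,D_k,f_k)$ with $f_k$ a morphism to $\PP^1_O$ and with
$V_k\setminus D_k=R_{A/O}(\Gm)\times U_k\subset\A^{p^k}_O$, where $U_k$ is a fibrewise dense
open subscheme of an affine space.

\'Etale locally, $R_{A/O}(\PP^1)$ is $(\PP^1)^p$ with its toric boundary, and
$\dlog f_1=\sum\dlog x_j$ vanishes nowhere. Blow up the strata of the boundary in order of
increasing dimension. The centers descend to $O$, and conjugate boundary components
become disjoint, so we get a good triple. Lemma \ref{triple}(1) gives $V_1$.

Given $V_k$, put $D_k'=D_k+f_k^{-1}(a_k^{-1})$. This has relative simple normal
crossings by Lemma \ref{triple}(2), and $1-a_kf_k$ is invertible outside it.
On $V_k^p$ take the boundary given by $D_k$ on the first factor and $D'_k$ on the others.
Then $f_{k+1}$ is invertible outside the boundary. The component of $\dlog f_{k+1}$
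along the first factor is $\dlog f_k$, so the triple is good.
Lemma \ref{triple}(1) gives $V_{k+1}$.

Put $\mathfrak X=f_n^{-1}(a_n^{-1})\subset V_n$. By Lemma \ref{triple}(2), it is smooth
over $O$ and $\mathfrak X\setminus D_n$ is dense in every fiber. This open part is a
fibrewise nonempty open subscheme of the hypersurface.
\end{proof}

\subsection{Characteristic zero}

In this subsection $\Char F=0$. By a theorem of Milnor, $\sigma_d$ is divisible by $p$ on
all smooth projective varieties of dimension $d$. We need the following form of
Rost's degree formula.

\begin{lemma}\label{degree}
Let $Z$ be an anisotropic integral projective variety of dimension $d$. Assume that $Z$
is smooth, or is a member of a base point free linear system on a smooth projective
variety; in the second case define $\sigma_d(Z)$ using a smooth member. Then
\[
\sigma_d(X')\equiv\deg(g)\,\sigma_d(Z)\pmod{p^2}
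\]
for every morphism $g:X'\to Z$ with $X'$ smooth, projective and integral of dimension $d$.
\end{lemma}

\begin{proof}
In both cases $Z$ has a fundamental class $[Z]$ in algebraic cobordism $\Omega_d(Z)$,
and $\sigma_d$ takes the value $\sigma_d(Z)$ on its push-forward to the point.
The kernel of $\Omega_*(Z)\to\CH_*(Z;\Z)$ is $\mathbb L_{>0}\,\Omega_*(Z)$, where
$\mathbb L$ is the Lazard ring \cite[Theorem 4.5.1]{LM}.
So $[X'\to Z]-\deg(g)[Z]$ is a sum of terms $\ell\cdot[U\to Z]$ with
$\ell\in\mathbb L_{>0}$ and $U$ smooth projective. If $\dim U>0$, then $\sigma_d$ vanishes
on $\ell\cdot[U]$. If $\dim U=0$, its value is $\sigma_d(\ell)\deg U$, which is
divisible by $p^2$.
\end{proof}

The analogue of the next proposition for Rost's original hypersurface is stated in
\cite[\S3]{Ro}. Our proof uses his device of towers of projective bundles carrying
forms of degree $p$; compare \cite{HW}.

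\begin{prop}\label{char0}
Assume $s\ne0$, and let $X$ be the variety of Proposition \ref{model} for $O=F$ and
the algebra $A$ defined by $\chi$. Then $\sigma_d(X)\not\equiv0\pmod{p^2}$, and $X$ is a
norm variety of $s$.
\end{prop}

\begin{proof}
\emph{Step 1: a singular model.}
We define smooth projective varieties $B_k$ of dimension $p^k-1$, with line bundles
$\cL_k$ and forms $\varphi_k:\cL_k^{\otimes p}\to\cO$. Start with $B_1=\PP(A)$,
$\cL_1=\cO(-1)$ and the norm form. Let $P_k\to B_k$ be the bundle of lines in
$\cO\oplus\cL_k$, with the form $\psi_k(x,y)=x^p-a_k\varphi_k(y)$ on $\cO(-1)$. Put
\[
B_{k+1}=B_k\times P_k^{p-1},\quad
\cL_{k+1}=\cL_k\boxtimes\cO(-1)^{\boxtimes(p-1)},\quad
\varphi_{k+1}=\varphi_k\boxtimes\psi_k^{\boxtimes(p-1)} .
\]
The chart $x=1$ of $P_k$ is the total space of $\cL_k$, and there $\psi_k=1-a_k\varphi_k$.
By induction, over a dense open subset of $B_k$, the complement of the zero section of
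$\cL_k$ is an open subset of $\A^{p^k}$ on which $\varphi_k=f_k$.
The divisor $Z=\{\psi_n=0\}\subset P_n$ misses the section $y=0$, so it is finite and flat
over $B_n$. Hence it is integral and birational to $X$.

\emph{Step 2: $Z(L)=\emptyset$ if $s_L\ne0$.}
We prove two claims for every field $L/F$.
\begin{itemize}
\item[$(\mathrm i_k)$] If $s^{(k-1)}_L\ne0$, each value $u$ of $\varphi_k$ at a nonzero
$L$-rational vector is nonzero and satisfies $s^{(k-1)}_L\cup(u)=0$.
\item[$(\mathrm{ii}_k)$] The same holds with $s^{(k)}$ and $\psi_k$ in place of
$s^{(k-1)}$ and $\varphi_k$.
\end{itemize}
Claim $(\mathrm i_1)$ is the standard property of the norm form. Claims $(\mathrm i_k)$ and
$(\mathrm{ii}_k)$ imply $(\mathrm i_{k+1})$ by multiplicativity. To deduce $(\mathrm{ii}_k)$
from $(\mathrm i_k)$, we may assume $y\ne0$. Put $c=a_k\varphi_k(y)$. Then
$s^{(k)}_L=s^{(k-1)}_L\cup(c)$, so $c$ is not a $p$th power and $x^p-c\ne0$.
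The Steinberg relations give $(c)\cup(x^p-c)=0$, which proves $(\mathrm{ii}_k)$.

Now $(\mathrm{ii}_n)$ gives the assertion. Thus $Z$ is anisotropic and $s_{F(X)}=0$.
By Nishimura's lemma, $X$ is anisotropic as well.

\emph{Step 3: the characteristic number.}
The bundles $\cL_k^{-1}$ on $B_k$ and $\cO(1)$ on $P_k$ are globally generated, by induction.
Let $\lambda_k$ and $\xi_k$ be their first Chern classes, and put
$e_k=\deg\lambda_k^{p^k-1}$. The relation $\xi_k(\xi_k-\lambda_k)=0$ gives
$\deg\xi_k^{p^k}=e_k$. Therefore $e_1=1$ and
\[
e_{k+1}=\frac{(p^{k+1}-1)!}{(p^k-1)!\,(p^k!)^{p-1}}\;e_k^p .
\]
The multinomial coefficient is prime to $p$, since the addition
$(p^k-1)+p^k+\dots+p^k$ has no carry in base $p$. So $e_n$ is prime to $p$.
As $Z$ belongs to the linear system of $\cO(p)$,
\begin{align*}
\sigma_d(Z)&=\deg\Bigl(p\xi_n\cdot\bigl(\sigma_d(T_{B_n})+\xi_n^d+(\xi_n-\lambda_n)^d-(p\xi_n)^d\bigr)\Bigr)\\
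&=p\bigl(\sigma_d(B_n)+(1-p^d)e_n\bigr)\equiv pe_n\pmod{p^2}.
\end{align*}
Apply Lemma \ref{degree} to a smooth projective variety mapping birationally to both
$X$ and $Z$. We get $\sigma_d(X)\equiv pe_n\pmod{p^2}$.

\emph{Step 4: genericity.}
Let $X_0$ be a norm variety of $s$, which exists by \cite{SJ} (see \cite[\S5d]{KM}).
It is isotropic over $F(X)$. So there is a smooth projective integral $X'$ of dimension
$d$ with morphisms $X'\to X$ and $X'\to X_0$ of degrees $m$ and $m_0$, where $p\nmid m$.
By Lemma \ref{degree}, $m\sigma_d(X)\equiv m_0\sigma_d(X_0)\pmod{p^2}$, whence
$p\nmid m_0$. Thus $X$ is isotropic over $F(X_0)$. Both varieties are smooth and complete,
so they are isotropic over the same fields.
\end{proof}

\subsection{Specialization}\label{spec}

Suppose that $\Char F>0$. Choose a complete discrete valuation ring $O$ with residue
field $F$ and fraction field $K$ of characteristic $0$. Lift $\chi$ to a cyclic \'etale
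$O$-algebra and each $a_k$ to a unit of $O$. This defines a symbol $\tilde s\in H^{n+1}(K)$.
For every extension $L/F$ there is a complete discrete valuation ring $O_L\supset O$, of
ramification index $1$, with residue field $L$. Let $K_L$ be its fraction field.
There is an injective homomorphism $H^{n+1}(L)\to H^{n+1}(K_L)$ taking a symbol to its lift.
This is classical if $\Char F\ne p$, and is due to Kato \cite{Ka} if $\Char F=p$. Hence
\begin{equation}\label{kato}
s_L=0\iff\tilde s_{K_L}=0 .
\end{equation}

\begin{lemma}\label{fibers}
Let $\mathfrak X$ be a smooth projective $O$-scheme with geometrically integral fibers.
If $\mathfrak X_K$ is a $p$-generic splitting variety of $\tilde s$, then $\mathfrak X_F$ is
a $p$-generic splitting variety of $s$.
\end{lemma}

\begin{proof}
A $0$-cycle on $\mathfrak X_{K_L}$ specializes to one of the same degree on $\mathfrak X_L$.
Conversely, a closed point of $\mathfrak X_L$ with residue field $L'$ lifts, by Hensel's lemma,
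to a point over an extension of $O_L$ of degree $[L':L]$. Now use \eqref{kato}.
\end{proof}

\begin{thm}\label{exist}
Let $s\ne0$ be a symbol over an arbitrary field $F$. There are a norm variety $X$ of $s$,
a Chow motive $\cR=(X,\rho)$, and a morphism $\theta:\cR\{b\}\to\cR$ such that:
\begin{enumerate}
\item $\sigma_d(X)$ is divisible by $p$ but not by $p^2$;
\item if $s_L=0$, then $\cR_L\simeq\bigoplus_{k=0}^{p-1}\Lambda\{kb\}$, and for $1\leq k\leq p-1$
the morphism $\theta_L$ maps the summand $\Lambda\{kb\}$ of $\cR_L\{b\}$ isomorphically onto
that of $\cR_L$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\Char F=0$, and take $X$ from Proposition \ref{char0}. The Rost motive $\cR$ of $s$
lives on $X$ by \cite[Theorem 4.1 and Proposition 3.4]{KM}. By \cite{V3}
(see \cite[Appendix RM]{KM}), there are exact triangles $\cX\{d\}\to\cR\to\cS$ and
$\cS\{b\}\to\cR\to\cX$. Over a field splitting $s$, the motives $\cX$, $\cS$ and $\cR$
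become the sums of the $\Lambda\{kb\}$ for $k=0$, for $0\leq k\leq p-2$, and for
$0\leq k\leq p-1$, respectively, and both triangles split.
So the composite $\cR\{b\}\to\cS\{b\}\to\cR$ is the required $\theta$.

Let $\Char F>0$, and take $\mathfrak X$ over $O$ from Proposition \ref{model}.
We have $\tilde s\ne0$ by \eqref{kato}, so the first case applies to $\mathfrak X_K$.
By Lemma \ref{fibers}, $X=\mathfrak X_F$ is a norm variety, and it has the same characteristic
numbers as $\mathfrak X_K$. Specialization of correspondences respects composition and
commutes with the base change $O\to O_L$ \cite[\S20.3]{Fu}. Specializing $\rho$ and
$\theta$ defines them over $F$. If $s_L=0$, then $\tilde s_{K_L}=0$, and specializing the
decomposition over $K_L$ gives (2).
\end{proof}

We call $\cR$ the \emph{Rost motive} of $s$. By (2), the projector $\rho$ preserves
degrees of $0$-cycles.

\section{Generic splitting varieties}

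In this section $F$ is an arbitrary field. For an equidimensional $F$-variety $Y$ and
an integer $i$, put
\[
\Sigma^i(Y)=\bigl\{y\in Y:\ s_{F(y)}=0,\ \operatorname{codim}y\in\{i-b,\,i-2b,\dots,i-(p-1)b\}\bigr\}.
\]
This set is empty for $i<b$. It is also empty for $i=b$ if $s$ is nonzero at the generic
points of $Y$.

\begin{thm}\label{main}
Let $V$ be a $p$-generic splitting variety of a symbol $s\in H^{n+1}(F)$. For every
equidimensional $Y$ and every $i$, the group of constant classes in $\CH^i(Y_{F(V)})$
modulo rational classes is a quotient of $\bigoplus_{\Sigma^i(Y)}\Z/p$.
In particular, all constant classes are rational if $\Sigma^i(Y)=\emptyset$.
\end{thm}

\begin{proof}
If $s=0$, then $C(V)=0$ by Lemma \ref{values}(2). Let $s\ne0$. By Lemma \ref{equiv} we may
replace $V$ by the variety $X$ of Theorem \ref{exist}. The degree $p$ extension defined by
$\chi$ splits $s$, so $X$ has a $0$-cycle of degree $p$. Hence $pC(X)=0$.

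We claim that the constant classes form the image of $\CH^i(\cR\times Y)$ in $N(F(X))$.
Let $\tilde\alpha\in\CH^i(X\times Y)$ restrict to $\alpha$, and let $\eta$ be the generic point
of $X$. Then $\tilde\alpha\circ\rho$ restricts to $\alpha(\rho_*[\eta])$. If $\alpha$ is constant,
this equals $\alpha$ by Lemma \ref{values}(1). For any $\alpha$ it is constant, since the
degree map is injective on $\CH_0(\cR_{F(X\times X)})$. This proves the claim.

We now argue as in \cite[Proposition 2.8]{KM}. Let $y\in Y$ have codimension $c$ and
closure $Y'$. The restriction
\[
\CH^{i-c}(\cR\times Y')\to\CH^{i-c}(\cR_{F(y)})
\]
is surjective, and its kernel is generated by classes supported over proper closed subsets
of $Y'$. For each $y$, choose lifts of a set of generators of the target. By induction on
$\dim Y'$, the push-forwards of all these lifts generate $\CH^i(\cR\times Y)$.

If $y\notin\Sigma^i(Y)$, then $\CH^{i-c}(\cR)\to\CH^{i-c}(\cR_{F(y)})$ is surjective by
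Theorem \ref{chow}. So the lifts can be taken of the form $u\times[Y']$ with $u\in\CH^{i-c}(\cR)$.
Such a class restricts over $F(X)$ to a multiple of $[Y']$ or to zero, hence to a rational
class. If $y\in\Sigma^i(Y)$, the target is $\Lambda$ and one lift suffices.
\end{proof}

Together with Example \ref{Atriv}, this gives:

\begin{cor}
If $V$ is moreover complete and $A$-trivial, then $\CH^i(Y)\to\CH^i(Y_{F(V)})$ is surjective
whenever $\Sigma^i(Y)=\emptyset$, and in particular for $i<b$.\qed
\end{cor}

No field splitting $s$ admits a better bound:

\begin{prop}\label{sharp}
Let $s\ne0$, and let $X$ be as in Theorem \ref{exist}. For every extension $L/F$ with
$s_L=0$, the map $\CH^b(X)\to\CH^b(X_L)$ is not surjective. If $L=F(V)$ with $V$ smooth and
geometrically integral, some constant class lies outside its image.
\end{prop}

\begin{proof}
Let $h$ generate $\CH^b(\cR_L)\simeq\Lambda$. By Theorem \ref{chow}, the class $ph$ comes from
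$\CH^b(\cR)$ and $h$ does not. Applying $\rho$, we see that $h$ does not come from $\CH^b(X)$.
For $L=F(V)$, the two images of $h$ lie in the torsion-free group $\CH^b(\cR_{F(V\times V)})$
and agree after multiplication by $p$. So they agree.
\end{proof}

\begin{rem}
The restriction to constant classes in Theorem \ref{main} is necessary. Let $n\geq2$ and let
$E$ be an elliptic curve. Then $V\times E$ is again a $p$-generic splitting variety, and the
generic point of $E$ gives a non-rational class in $\CH^1(E_{F(V\times E)})$.
\end{rem}

\section{Explicit splitting varieties}\label{explicit}

Throughout this section $s\ne0$.

\subsection{Standard norm varieties}

Let $\Char F\ne p$. For a unit $a$, let $T_a\subset\Gm^p$ be given by $x_1\cdots x_p=a$.
Let $W_1$ be the Severi--Brauer variety of the cyclic algebra $(\chi,a_1)$, and put
\[
W_k=\bigl((W_{k-1}^p\setminus\text{diagonals})\times T_{a_k}\bigr)/S_p .
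\]
We call $W=W_n$ the \emph{open standard norm variety}. It is smooth and geometrically integral
of dimension $d$. In characteristic $0$, it is birational to the standard norm variety of
\cite{SJ} and \cite[\S5d]{KM}. In that case any smooth compactification of $W$ is an
$A$-trivial norm variety of $s$ \cite[Theorem 5.8]{KM}.

\begin{prop}\label{standard}
Some dense open subset of $W$ is a $p$-generic splitting variety of $s$.
For all $Y$ and $i$, every class in $\CH^i(Y_{F(W)})$ is constant.
The variety $W$ becomes rational over an extension of degree $p$.
\end{prop}

\begin{proof}
Over the extension defined by $\chi$, the variety $W_1$ is a projective space. If $W_{k-1}$ is
birational to $\A^m$, then $W_k$ is birational to $(\A^{mp}\times T_{a_k})/S_p$. Generically this
is a vector bundle over $T_{a_k}/S_p\simeq\A^{p-1}$. This proves the last assertion.

A $0$-cycle on a smooth projective variety can be moved into any dense open subset. So in
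characteristic $0$ the other assertions follow from the results just quoted and Example
\ref{Atriv}. Let $\Char F>0$, take $O$ as in \S\ref{spec}, and construct the $W_k$ over $O$.

We claim that there are a smooth projective $O$-scheme $C_k$ with geometrically integral fibers,
fibrewise dense open subschemes $C_k^\circ\subset C_k$ and $W_k^\circ\subset W_k$, and a finite
\'etale morphism $C_k^\circ\to W_k^\circ$ of degree $m_k$ prime to $p$.
Take $C_1=W_1$. For the inductive step, embed $T_a$ into $\PP^{p-1}$ by $x_j=y_{j+1}/y_j$ for
$j<p$ and $x_p=ay_1/y_p$. The cyclic permutation of the $x_j$ extends to the automorphism
$(y_1:\dots:y_p)\mapsto(y_2:\dots:y_p:ay_1)$. With $a=a_k$, consider the stack
\[
\bigl[(C_{k-1}^p\times\PP^{p-1})/(\Z/p)\bigr].
\]
Since $p$ is invertible in $O$, it is smooth and tame over $O$ with diagonalizable stabilizers.
By Bergh's theorem \cite[Theorem 1.2]{Be}, such a stack admits a sequence of blow-ups and root
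constructions, with centers smooth over $O$, after which its coarse space is smooth over $O$.
On coarse spaces these operations are projective and fibrewise birational. Let $C_k$ be the
resulting coarse space. Over a fibrewise dense open subscheme of $W_k$, the natural rational map
$C_k\dashrightarrow W_k$ restricts to a finite \'etale cover of degree $m_{k-1}^p\,(p-1)!$.
This proves the claim. Write $\pi:C^\circ\to W^\circ$, $C$ and $m$ for the case $k=n$.

Let $\overline W$ be a smooth compactification of $W_K$. The rational map
$C_K\dashrightarrow\overline W$ has degree prime to $p$, so $C_K$ is a $p$-generic splitting variety
of $\tilde s$. By Lemma \ref{fibers}, $C_F$ is one for $s$. Hence so are $C_F^\circ$ and $W_F^\circ$.

Let $L=F(W\times W)$, with generic points $w_1,w_2\in W^\circ(L)$. Lift them to points
$\tilde w_1,\tilde w_2\in W^\circ(O_L)$. These have the same class in $\CH_0(\overline W_{K_L})$, by
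$A$-triviality. Applying the transposed graph of $\pi$ and then specializing, we find that the
fibers $\pi^{-1}(w_1)$ and $\pi^{-1}(w_2)$ have the same class in $\CH_0(C_L)$. For
$\alpha\in N(F(W))$, the values of $\pi^*\alpha$ at these fibers are $m\alpha(w_1)$ and
$m\alpha(w_2)$. Since $C_F$ is complete and $p\nmid m$, the class $\alpha$ is constant.
\end{proof}

\subsection{A hypersurface in characteristic $p$}

Let $\Char F=p$. Write $\Phi$ for the inverse Cartier operator, so that
$\Phi(c\,\omega)=c^p\omega$ for a logarithmic form $\omega=\dlog x_1\wedge\dots\wedge\dlog x_n$. Then
$H^{n+1}(F)$ is the cokernel of $\Phi-1:\Omega^n_F\to\Omega^n_F/d\Omega^{n-1}_F$, and $s$ is the class of
$a_0\dlog a$, where $\dlog a=\dlog a_1\wedge\dots\wedge\dlog a_n$.

As $s\ne0$, the field $F'=F(u_1,\dots,u_n)$ with $u_k^p=a_k$ has degree $p^n$ over $F$.
View $F'$ as an affine space over $F$, with points $w=\sum_Iw_Iu^I$, where $I\in\{0,\dots,p-1\}^n$.
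Then $w^p=\sum_Ia^Iw_I^p$. Put
\[
G=\{w^p-w_0=0\},\qquad W=\{w^p-w_0=a_0\}.
\]
Thus $G$ is a smooth commutative group killed by $p$, and $W$ is a $G$-torsor. Over $F'$, the linear
forms $\sum u^Iw_I$ and $w_0$ are part of a coordinate system, so $W_{F'}\simeq\A^d$.
For $p=2$, the projective closure of $W$ is the quadric of a Pfister neighbor. Forms of degree $p$
attached to Kato--Milne symbols were studied by Chapman and McKinnie \cite{CM}.

We use the following lemma of Kato (\cite[\S1]{Ka}; see also \cite[\S9.6]{GS}).

\begin{lemma}[Kato]\label{katolemma}
Let $L$ be a $p$-special closure of a field finitely generated over $\F_p$, with $p$-basis
$t_1,\dots,t_r$. For $J=(j_1<\dots<j_n)$ put $\omega_J=\dlog t_{j_1}\wedge\dots\wedge\dlog t_{j_n}$, and let
$\Omega_{<J}$ be the $L$-span of the $\omega_{J'}$ with $J'<J$ in the lexicographic order. If $c\in L$ and
$(c^p-c)\omega_J\in\Omega_{<J}+d\Omega^{n-1}_L$, then $c\,\omega_J$ is congruent modulo $\Omega_{<J}$ to a
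sum of logarithmic forms.
\end{lemma}

\begin{cor}\label{generic}
For every extension $L/F$, we have $s_L=0$ if and only if $W(L)\ne\emptyset$.
In particular, $W$ is a $p$-generic splitting variety of $s$.
\end{cor}

\begin{proof}
The forms $a^Iw_I^p\dlog a$ with $I\ne0$ are exact. So a point $w\in W(L)$ gives
$a_0\dlog a\equiv(w_0^p-w_0)\dlog a$ modulo exact forms, and $s_L=0$.

Conversely, let $s_L=0$. Suppose first that some $a_k$ lies in the field generated by $L^p$ and the
other elements among $a_1,\dots,a_n$. Substituting this expression for the last factor in
$1=a_k^{-p}a_k^{p-1}a_k$, we get $1=\sum_{I\ne0}a^Ic_I^p$ with $c_I\in L$.
Then $w_0=-a_0$, $w_I=a_0c_I$ is a point of $W$.

Otherwise $a_1,\dots,a_n$ are $p$-independent in $L$. We may assume that $L$ is finitely generated over
$\F_p$. Since $G$ is killed by $p$, a $G$-torsor that is trivial over an extension of degree prime to $p$
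is trivial. So we may pass to a $p$-special closure. Choose a $p$-basis starting with $a_1,\dots,a_n$, and
write $a_0\dlog a\equiv(\Phi-1)\omega$ with $\omega=\sum c_J\omega_J$. If the largest $J$ with $c_J\ne0$ is not
$(1,\dots,n)$, then Lemma \ref{katolemma} applies to $c_J\omega_J$. Subtracting logarithmic forms from $\omega$
then lowers $J$ without changing $(\Phi-1)\omega$. We arrive at $\omega=w_0\dlog a$.

Thus $g\dlog a$ is exact for $g=a_0-w_0^p+w_0$. This form is closed, so $g\in L^p(a_1,\dots,a_n)$, say
$g=\sum a^Ig_I^p$. The Cartier operator sends it to $g_0\dlog a$, so $g_0=0$. Setting $w_I=g_I$ for $I\ne0$
gives a point of $W$.
\end{proof}

The next lemma is the top degree case of Kato's argument. We include the proof.

\begin{lemma}\label{top}
Let $L$ be a $p$-special field of characteristic $p$, and let $E/L$ be an extension of degree $p^m$ with
$E^p\subset L$. Every non-exact form $\omega\in\Omega^m_{E/L}$ equals
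$c\dlog y_1\wedge\dots\wedge\dlog y_m$ for some $c\in L^\times$ and $y_j\in E^\times$.
\end{lemma}

\begin{proof}
We induct on $m$, the case $m=0$ being clear. For any $p$-basis $y$ of $E/L$, the exact top forms are the
$L$-span of the $y^I\dlog y$ with $I\ne0$. They form a hyperplane. Choose $L\subset L_1\subset E$ with
$[L_1:L]=p$. For $1\leq j\leq p-1$, exactness of $x^j\omega$ is one homogeneous equation of degree $j$ in
$x\in L_1$. The common zero locus in $\PP(L_1)=\PP^{p-1}_L$ carries a $0$-cycle of degree $(p-1)!$, so it has
an $L$-point $y_1$. As $\omega$ is not exact, $y_1\notin L$.

Write $\omega=\dlog y_1\wedge\omega'$ with $\omega'\in\Omega^{m-1}_{E/L_1}$. The form $\omega'$ is not exact. By
induction, $\omega=c\dlog y_1\wedge\dots\wedge\dlog y_m$ with $c=\sum_{j=0}^{p-1}c_jy_1^j$ and $c_j\in L$.
Exactness of $y_1^j\omega$ gives $c_{p-j}=0$ for $1\leq j\leq p-1$. So $c\in L$.
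\end{proof}

\begin{prop}\label{hyper}
For all $Y$ and $i$, every class in $\CH^i(Y_{F(W)})$ is constant.
\end{prop}

\begin{proof}
Let $U=R_{F'/F}(\Gm)^n$, an open subset of an affine space. Define a morphism $\lambda$ from $U$ to the
affine space $F'$ by the identity of relative forms
\[
\dlog y_1\wedge\dots\wedge\dlog y_n=\lambda(y)\dlog u_1\wedge\dots\wedge\dlog u_n ;
\]
that is, $\lambda(y)=\det(u_ky_j^{-1}\partial y_j/\partial u_k)$. The relative inverse Cartier operator fixes
the left side modulo exact forms. This means that $\lambda(y)^p=\lambda(y)_0$, so $\lambda$ maps $U$ to $G$.

Let $L$ be a $p$-special closure of $F(W\times W)$. It is separable over $F$, so $E=L\otimes_FF'$ is a field.
We claim that $\lambda:U(L)\to G(L)$ is surjective. We have $\lambda(1)=0$. A nonzero $w\in G(L)$ has
$w_0=w^p\ne0$, so $w\dlog u$ is not exact. By Lemma \ref{top}, $w=c\lambda(y)$ with $c\in L^\times$. Since $w$ and
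$\lambda(y)$ both lie in $G$, we get $c^p=c$. Replacing $y_1$ by a power makes $c=1$.

Let $\eta_1,\eta_2\in W(L)$ be the two generic points. By the claim, both are images of $L$-points under the
morphism $U_L\to W_L$, $y\mapsto\eta_1+\lambda(y)$. Let $\alpha\in N(F(W))$. By homotopy invariance, the pull-back of
$\tilde\alpha$ to $U_L\times Y$ comes from $Y_L$. Hence $\alpha(\eta_1)=\alpha(\eta_2)$ in $N(L)$.
Finally, $N(F(W\times W))\to N(L)$ is injective by a transfer argument.
\end{proof}

\subsection{Integer coefficients}

\begin{thm}\label{mainZ}
Let $F$ be any field and $W$ the variety attached above to a nonzero symbol. Then
$\CH^i(Y;\Z)\to\CH^i(Y_{F(W)};\Z)$ is surjective for every equidimensional $Y$ and every $i$ with
$\Sigma^i(Y)=\emptyset$, and in particular for $i<b$.
\end{thm}

\begin{proof}
The cokernel vanishes after tensoring with $\Z_{(p)}$. This follows from Theorem \ref{main}, with
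Proposition \ref{standard} if $\Char F\ne p$, and with Corollary \ref{generic} and Proposition \ref{hyper} if
$\Char F=p$. The variety $W$ becomes rational over an extension of degree dividing $p^n$, and over that
extension the map is surjective by homotopy invariance. Taking norms shows that $p^n$ kills the cokernel.
\end{proof}

\section*{}
\appendix
\renewcommand{\thesection}{MO}
\section{Milnor operations}\label{MO}

In both appendices, $H^{*,*}$ is motivic cohomology with coefficients in $\F_p$, unless other coefficients are
shown. Over any field we use the motivic Eilenberg--Mac Lane spectra pulled back from the prime field. On
smooth varieties they represent higher Chow groups.

The operations $\beta$ and $P^r$ act on the mod $p$ spectrum and satisfy the Adem relations and the Cartan
formula. This is proved in \cite{V1,HKO} if $\Char F\ne p$, and in \cite{AE} if $\Char F=p$
(see also \cite{BHop}). They give operations $Q_r$ of bidegree $(2p^r-1,p^r-1)$, with $Q_0=\beta$, and for
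$r\geq1$ operations $q_r$ of bidegree $(2p^r-2,p^r-1)$. We use the following properties.
\begin{itemize}
\item[(a)] The $Q_r$ anticommute and have square zero, and $Q_r=\pm(\beta q_r-q_r\beta)$ for $r\geq1$.
\item[(b)] $Q_r(xy)=Q_r(x)y\pm xQ_r(y)$, provided that one of $x,y$ is killed by all $Q_j$ with $j<r$.
\item[(c)] $q_r(t)=\sigma_{p^r-1}(\mathcal E)\,t$ for the Thom class $t$ of a virtual bundle $\mathcal E$.
\end{itemize}
For $\Char F\ne p$ see \cite[\S\S13--14]{V1}. If $\Char F=p$, the elements $\rho$ and $\tau$ that occur in the
relations for $p=2$ vanish. So for every $p$ the relations are those of Milnor's Hopf algebra \cite{Mi}, dual to
an exterior algebra on the $\tau_r$ tensored with a polynomial algebra on the $\xi_r$. There (a) holds, and $Q_r$
and $q_r$ are primitive, which gives (b). Property (c) follows by the splitting principle from
$\sum_rP^r(c_1)=c_1+c_1^p$.

The next lemma is Voevodsky's (\cite[\S3]{V2}, \cite[\S4]{V3}). We recall the proof, to show that it needs no
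assumption on the characteristic.

\begin{lemma}\label{acyclic}
Let $V$ be smooth projective of dimension $e=p^r-1$, where $r\geq1$, with $\sigma_e(V)=pm$ and $p\nmid m$.
Let $E$ be a motivic spectrum with $H^{*,*}(E\wedge V_+)=0$. Then $\ker Q_r=\operatorname{im}Q_r$ on $H^{*,*}(E)$.
\end{lemma}

\begin{proof}
Let $D$ be the Thom spectrum of $-T_V$, with Thom class $t\in H^{-2e,-e}(D,\Z)$. There is a morphism from the
sphere spectrum to $D$ which induces the degree map of $0$-cycles on $H^{0,0}$ \cite[Theorem 2.11]{V2}. Let $C$ be
its cone and $\partial$ the connecting homomorphism.

The point has no cohomology in negative weights. So $t$ lifts uniquely to $\tilde t\in H^{-2e,-e}(C,\Z)$, and
$H^{2j+1,j}(C)=0$ for $j<0$. Hence $Q_j\tilde t=0$ for $j<r$, and $Q_r\tilde t=\pm\beta q_r\tilde t$ by (a). The class
$q_r\tilde t\in H^{0,0}(C)$ is determined by its restriction to $D$. By (c), this restriction is the reduction of the
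integral class $-\sigma_e(T_V)t$, whose degree is $-pm$. The definition of the Bockstein therefore gives
\[
Q_r\tilde t=\pm m\,\partial(1).
\]

By the Thom isomorphism, $H^{*,*}(E\wedge D)=0$. So $\partial:H^{*,*}(E)\to H^{*+1,*}(E\wedge C)$ is bijective.
Given $y$ with $Q_ry=0$, write $y\wedge\tilde t=\partial y'$. Applying $Q_r$ and using (b), we get $Q_ry'=\pm my$.
\end{proof}

\begin{lemma}[Adams--Margolis \cite{AM}]\label{free}
Let $M$ be a bounded below graded module over the exterior $\F_p$-algebra on generators $Q_0,\dots,Q_n$ of
distinct positive degrees. If $\ker Q_r=\operatorname{im}Q_r$ for all $r$, then $M$ is free.
\end{lemma}

\begin{proof}
Multiplication by $Q_0$ identifies $M/Q_0M$ with a shift of $Q_0M$. For $r\geq1$, the sequence
$0\to Q_0M\to M\to M/Q_0M\to0$ then shows that the $Q_r$-homology of $M/Q_0M$ is periodic, with nonzero period
$\deg Q_r-\deg Q_0$. Being bounded below, it vanishes. By induction, $M/Q_0M$ is free over the exterior algebra on
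$Q_1,\dots,Q_n$. Lifting a basis gives a map from a free module to $M$ that is bijective modulo $Q_0$.
It is then bijective on the images of $Q_0$, hence bijective.
\end{proof}

\renewcommand{\thesection}{CG}
\renewcommand{\thesubsection}{\thesection-\Roman{subsection}}
\section{Chow groups in arbitrary characteristic}\label{CG}

Let $s\ne0$ be a symbol over any field $F$, and let $X,\cR,\theta$ be as in Theorem \ref{exist}.

\subsection{Two triangles}

We work with modules over the motivic Eilenberg--Mac Lane spectrum with coefficients in $\Lambda$. Let $\cX$ be the
\v Cech simplicial scheme of $X$, and let $\tX$ be the cone of $\cX_+\to S^0$. We use the same letters for their motives.

The space $\tX$ becomes contractible over $X$. So $\tX\otimes M(X)=0$ and $\cR\otimes\cX=\cR$. Moreover, the degree of any
$0$-cycle on $X_L$ kills the motive $\tX_L$. Thus $p$ kills $\tX$, and $\tX_L=0$ whenever $s_L=0$. We also use the
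following consequence of localization and continuity \cite[Proposition B.3]{BHoy}:
\begin{itemize}
\item[$(*)$] if a motive $M$ vanishes over every residue field of a smooth variety $V$, then $M\otimes M(V)=0$.
\end{itemize}
As $\cR$ is a summand of $M(X)$, we have, with either coefficient ring,
\begin{equation}\label{vanish}
H^{i,j}(\cR)=0\quad\text{if } j<0,\text{ or } i>2j,\text{ or } i-j>d .
\end{equation}

We first recover Voevodsky's triangles from $\theta$; a related argument appears in \cite{Se}.

\begin{lemma}
There are a motive $\cS$ and exact triangles
\begin{gather}
\cX\{d\}\to\cR\to\cS\to\cX\{d\}[1],\label{first}\\
\cS\{b\}\to\cR\to\cX\to\cS\{b\}[1],\label{second}
\end{gather}
such that $\theta$ is the composite $\cR\{b\}\to\cS\{b\}\to\cR$.
\end{lemma}

\begin{proof}
The fundamental class and the structure morphism of $X$ give morphisms $\iota:\Lambda\{d\}\to\cR$ and $\cR\to\Lambda$.
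Tensoring with $\cX$ gives $\cX\{d\}\to\cR$ and $\cR\to\cX$. Define $\cS$ by \eqref{first}. The composite
$\theta\circ\iota\{b\}$ lies in $\CH_{d+b}(X)=0$, so $\theta$ factors through a morphism $\cS\{b\}\to\cR$.

The motive $\cS$ lies in the localizing subcategory generated by the twists of the $M(X^m)$ with $m\geq1$, and these admit
no nonzero morphisms to shifts of $\tX$. Therefore
\[
\Hom(\cS\{b\},\cX)=\Hom(\cS\{b\},\Lambda)=H^{-2b,-b}(\cS,\Lambda)=0 .
\]
So $\cR\to\cX$ factors through a morphism $g$ from the cone of $\cS\{b\}\to\cR$ to $\cX$. By Theorem \ref{exist}(2), $g$ is an
isomorphism over every residue field of $X$. By $(*)$, its cone $M$ satisfies $M\otimes M(X)=0$, hence $M\otimes\cX=0$.
Since $M\simeq M\otimes\cX$, we get $M=0$.
\end{proof}

\subsection{Cohomology of the \v Cech scheme}

Put $H_e=\bigoplus_jH^{j+e,j}(\cX)$ and $H_+=\bigoplus_{e\geq1}H_e$. The operation $Q_r$ maps $H_e$ to $H_{e+p^r}$.
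For $I\subset\{0,\dots,n\}$ let $Q_I=\prod_{r\in I}Q_r$, and let $Q=Q_0Q_1\cdots Q_n$.

\begin{lemma}\label{structure}
We have $H_0=K^M_*(F)/p$, and $H_+$ is a free module over the exterior algebra on $Q_0,\dots,Q_n$. The symbol $s$ determines a
class $\delta\in H^{n+1,n}(\cX)$, compatibly with field extensions, and $Q\delta\ne0$.
\end{lemma}

\begin{proof}
The motivic complex $\F_p(j)$ is the truncation $\tau_{\leq j}$ of the derived direct image of its \'etale version.
This holds by \cite{V3,GL2} if $\Char F\ne p$, and by \cite{GL1} if $\Char F=p$. Since $X$ is smooth, $\tX$ is \'etale locally
contractible. Hence $H^{i,j}(\tX)=0$ for $i\leq j+1$, and $H^{n+2,n}(\tX)$ is the kernel of
$H^{n+1}(F)\to H^0(X,\mathcal H^{n+1})$. Here $\mathcal H^{n+1}$ is the Zariski sheaf of \'etale cohomology with coefficients in
$\Z/p(n)$. Its sections embed into $H^{n+1}(F(X))$ by the Gersten property (\cite{BO}; \cite{Sh} in characteristic $p$).
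So $s$ lies in this kernel.

As $H^{i,j}(F)=0$ for $i>j$, it follows that $H_0=K^M_*(F)/p$ and that the connecting homomorphism identifies $H_+$ with
$H^{*,*}(\tX)$. Let $\delta\ne0$ correspond to $s$.

The operation $Q_0$ is acyclic on $H^{*,*}(\tX)$, because $p$ kills $H^{*,*}(\tX,\Lambda)$. For $1\leq r\leq n$, let $X_r$ be the norm
variety given by Theorem \ref{exist} for $s^{(r)}\ne0$. All its residue fields split $s$, so $\tX\otimes M(X_r)=0$ by $(*)$.
By Lemma \ref{acyclic}, $Q_r$ is acyclic too. Lemma \ref{free}, applied to the grading by $e$, gives freeness.
Finally, $\delta$ has the least possible degree $e=1$. So it is part of a basis, and $Q\delta\ne0$.
\end{proof}

The next proposition follows the method of \cite{OVV} and \cite{MS}.

\begin{prop}\label{span}
In weights $j\leq d$, the group $H_+$ is spanned by the classes $x\,Q_I\delta$ with $x\in K^M_*(F)$ and $I\subset\{0,\dots,n-1\}$.
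\end{prop}

\begin{proof}
The connecting morphisms of \eqref{second} and \eqref{first} compose to a morphism $\cX\to\cX\{pb\}[2]$, that is, to a class
$\gamma\in H^{2pb+2,pb}(\cX)$. Up to sign, multiplication by $\gamma$ is the composite
\[
H^{i,j}(\cX)\to H^{i+2d+1,\,j+d}(\cS)\to H^{i+2pb+2,\,j+pb}(\cX).
\]
By \eqref{vanish}, the first map is surjective for $i\geq j$ and injective for $i>j$, and the second is bijective for $i\geq j$.
So $\gamma:H_e\to H_{e+pb+2}$ is surjective for $e\geq0$ and injective for $e\geq1$.

The operation $Q$ raises $e$ by $pb+1$ and the weight by $pb-n$. Thus $Q\delta$ lies in $\gamma\cdot H^{0,0}(\cX)$. As $Q\delta\ne0$,
we may rescale so that $\gamma=Q\delta$. Then $Q_0,\dots,Q_n$ kill $\gamma$. By (b), they commute with multiplication by $\gamma$.
They also commute up to sign with multiplication by $K^M_*(F)$, which they kill for degree reasons.

Let $y\in H_e$ have weight $j\leq d$, with $e\geq1$. Write $Qy=\gamma z$, where $z\in H_{e-1}$ has weight $j-n$.
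If $e=1$, then $z\in K^M_{j-n}(F)/p$ and $Q(y\pm z\delta)=0$ for a suitable sign. If $e>1$, then $\gamma Q_rz=Q_rQy=0$, so
$Q_rz=0$ for all $r\leq n$. By freeness, $z=Qy'$ with $y'$ of weight $j-pb<0$. So $z=0$ and $Qy=0$.

In a free module, the kernel of $Q$ is the sum of the images of the $Q_r$. So in both cases
$y\in K^M_*(F)\delta+\sum_rQ_rH_+$. Induction on $e$ shows that $y$ is a combination of classes $xQ_I\delta$.
Those with $n\in I$ have weight $\geq n+d$ and do not occur.
\end{proof}

Put $\mu=Q_0\cdots Q_{n-1}\delta$. For $1\leq r\leq n-1$, let $\mu_r$ be the same expression with $Q_r$ omitted.
These classes are nonzero, since $Q\delta\ne0$.

\begin{cor}\label{integral}
For $1\leq j\leq d$, reduction modulo $p$ identifies
\begin{align*}
H^{2j+1,j}(\cX,\Lambda)&=\begin{cases}\F_p\,\mu,& j=b,\\ 0,&\text{otherwise};\end{cases}\\
H^{2j,j}(\cX,\Lambda)&=\begin{cases}\F_p\,\mu_r,& j=b-p^r+1,\ 1\leq r\leq n-1,\\
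K^M_1(F)\,\mu,& j=b+1,\\ 0,&\text{otherwise}.\end{cases}
\end{align*}
\end{cor}

\begin{proof}
For $i>j$, the group $H^{i,j}(\cX,\Lambda)=H^{i+1,j}(\tX,\Lambda)$ is killed by $p$. So it embeds into $H^{i,j}(\cX)$, with image
$\ker Q_0=\operatorname{im}Q_0$. By Proposition \ref{span}, this image is spanned by classes $xQ_I\delta$ with $x\in K^M_m(F)$ and
$0\in I\subset\{0,\dots,n-1\}$. Such a class has
\[
2j-i=m+n-1-|I|,\qquad j=m+n+\sum_{r\in I}(p^r-1).
\]
If $i=2j+1$, then $m=0$ and $|I|=n$. If $i=2j$, then either $m=0$ and $|I|=n-1$, or $m=1$ and $|I|=n$.
\end{proof}

\subsection{The Chow groups}

In characteristic $0$, the following table is \cite[Theorem RM.10]{KM}, and the last step of the proof is the same as there.

\begin{thm}\label{chow}
Let $\cR$ be the Rost motive of a nonzero symbol $s$ over an arbitrary field $F$. Then
\[
\CH^j(\cR)\simeq\begin{cases}
\Z_{(p)},& j=0,\\
p\Z_{(p)},& j=kb,\ 1\leq k\leq p-1,\\
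\Z/p,& j=kb-p^r+1,\ 1\leq k\leq p-1,\ 1\leq r\leq n-1,\\
0,&\text{otherwise}.
\end{cases}
\]
If $s_L\ne0$, the map $\CH^j(\cR)\to\CH^j(\cR_L)$ is bijective for all $j$. If $s_L=0$, it is surjective unless $j=kb$ with
$1\leq k\leq p-1$, in which case its cokernel is $\Z/p$.
\end{thm}

\begin{proof}
We may assume $1\leq j\leq d$. By \eqref{first}, $H^{2(j-b),j-b}(\cS,\Lambda)=\CH^{j-b}(\cR)$, because $j-b<d$.
So \eqref{second} gives an exact sequence
\[
H^{2j,j}(\cX,\Lambda)\to\CH^j(\cR)\xrightarrow{\theta^*}\CH^{j-b}(\cR)\to H^{2j+1,j}(\cX,\Lambda)\to0 .
\]
We apply Corollary \ref{integral}. For $j<b$, the motive $\cS\{b\}$ has no cohomology in weight $j$, so the first map is bijective.
For $j=b$, the sequence becomes
\[
0\to\CH^b(\cR)\to\Lambda\to\F_p\,\mu\to0 .
\]
For $j>b$, the last group vanishes. The first map is zero as well, since $\mu$ vanishes on $\cR$ by \eqref{vanish}.
So $\theta^*$ is bijective for $j>b$, and the table follows.

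The sequence is compatible with field extensions. If $s_L\ne0$, the same description holds over $L$, with the images of $\mu$ and
the $\mu_r$ as generators. Hence the change of field map is bijective. If $s_L=0$, then $\CH^j(\cR_L)$ is $\Lambda$ when $b$ divides $j$
and is zero otherwise. Moreover, $\theta_L^*$ is bijective for $b\leq j\leq d$, by Theorem \ref{exist}(2). So the cokernel is $\Z/p$
for $j=b$, and therefore for every $j=kb$ with $1\leq k\leq p-1$.
\end{proof}

\end{document}
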